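\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Rad}{\operatorname{Rad}}

\title{Semistable bundles and the Lebesgue--Nagell equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lebesgue--Nagell, Ramanujan--Nagell, Fermat--Catalan, Thue--Siegel principle, semistability, interpolation determinants}
\subjclass[2020]{11D61, 11D41, 11J68, 14H60}

\begin{document}

\begin{abstract}
Fix $m\geq 2$. We show that every coprime solution of
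\[ x^m\pm q^\alpha=\pm y^n, \qquad q,y\geq 2, \]
satisfies $\max\{n,\alpha\}\leq\exp((\log qy)^{3/4+o(1)})$, and that $n\leq \exp((\log q)^{3/4+o(1)})$ if $y^n$ is at most a fixed power of $q^\alpha$. For the generalized Ramanujan--Nagell equation $x^2+D=y^n$ we obtain $n\ll_\epsilon y^\epsilon\log 3|D|$. These bounds are effective and unconditional. Earlier bounds involve a class number, a regulator or a conductor, and so grow like a power of the base. We avoid these quantities by attaching a semistable vector bundle to a solution.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Lebesgue--Nagell equation}
\begin{equation}\label{LN}
x^2+D=y^n, \qquad \gcd(x,y)=1,
\end{equation}
asks for the perfect powers at a given distance from a square. One usually fixes the prime divisors of $D$ and lets $x$, $y$ and $n$ vary. When $y$ and $D$ are fixed instead, (\ref{LN}) is called the \emph{generalized Ramanujan--Nagell equation}. In both problems the first task is to bound $n$.

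Bennett and Siksek \cite{BeSi} solved (\ref{LN}) in most of the cases $D=\pm q^\alpha$ with $q<100$ prime. Bennett, Michaud-Jacobs and Siksek \cite{BMS} used $\Q$-curves to treat $D=-41^\alpha$ and $D=-97^\alpha$ for odd $\alpha$ and even $y$, and Lombardo \cite{Lom} has recently settled $D=-2,-3,-5$. These results rest on computations specific to each $q$. Much less is known uniformly in $q$. For $q$ prime and $y$ odd, Bugeaud \cite{Bu} obtained bounds of the shape
\begin{equation}\label{Bug}
n\ll q^2\log^2 q
\end{equation}
for the two equations $x^2-q^\alpha=\pm y^n$. For fixed $y$, lower bounds for $|x^2-y^n|$ go back to Schinzel \cite{Sch}. The hypergeometric method gives strong ones for special $y$ \cite{Beu,BaBe}, and linear forms in logarithms give $n\ll_y\log 3|D|$ for all $y$ \cite{BeBu}; see also \cite{Bu26}.

The general arguments share an obstruction. They factor (\ref{LN}) in $\Q(\sqrt{-D})$ or in $\Q(\sqrt y)$, and then pay for the class number and the regulator, whose product is about the square root of the discriminant. The same obstruction accounts for the exponent $1/2$ in Pasten's recent bound for Mordell's equation \cite{Pa1}. The height bounds that come from modularity \cite{MuPa,vKM} are likewise polynomial in the conductor of the Frey--Hellegouarch curve.

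We give a method in which neither class groups nor units appear. It applies with any fixed exponent $m$ in place of $2$. Put
\[ \Psi(t)=\exp\big((\log t)^{3/4}(\log\log t)^{1/4}\big) \quad\text{for } t\geq 16, \]
and $\Psi(t)=\Psi(16)$ for $1\leq t<16$. Every fixed power of $\Psi(t)$ is $t^{o(1)}$. Throughout, $c,c_0,c_1,\dots$ denote effectively computable positive constants depending only on $m$.

\begin{mainthm}\label{thm1}
Let $m\geq 2$, and suppose that
\begin{equation}\label{FC}
x^m\pm q^\alpha=\pm y^n
\end{equation}
for some choice of signs, where $x,y,q,n,\alpha$ are positive integers with $q,y\geq 2$ and $\gcd(x,y)=1$.
\begin{enumerate}
\item[(i)] We have $\max\{n,\alpha\}\leq\Psi(qy)^c$.
\item[(ii)] If $y^n\leq q^{\kappa\alpha}$ for some real $\kappa\geq 1$, then $n\leq\Psi(q^\kappa)^c$.
\end{enumerate}
\end{mainthm}

Here $q$ need not be prime. For the equation $x^2+y^n=q^\alpha$ we may take $\kappa=1$, so that (\ref{Bug}) is replaced by $n\leq\Psi(q)^c$, with no condition on $y$. Part (i) can be read as a subexponential form of Szpiro's conjecture for the Frey--Hellegouarch curve $G:Y^2=X^3+4xX^2+4y^nX$ of \cite[Section 2]{BMS}. This curve has bad reduction at the odd primes dividing $qy$, so if $qy$ is squarefree then $\log|\Delta_G|\leq N_G^{o(1)}$. For (\ref{LN}) with $D=\pm q^\alpha$ we obtain the following.

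\begin{maincor}\label{cor2}
Let $\epsilon>0$, and let $q$ exceed an effective constant depending on $\epsilon$. If $x^2\pm q^\alpha=y^n$ with $\alpha\geq1$, $|y|\geq 2$, $\gcd(x,y)=1$ and $n>q^\epsilon$, then
\[ |y|>q^{(\log q)^{1/4}} \quad\text{and}\quad |y|^n>(q^\alpha)^{(\log q)^{1/4}}. \]
\end{maincor}

We are not able to exclude the solutions left by Corollary \ref{cor2}, in which $x^2$ and $y^n$ are extremely close. The reason is explained at the end of Section 5. We also do not compute our constants, and no individual equation is solved here.

Theorem \ref{thm1} comes from a result for arbitrary $D$. We write $\Rad(D)$ for the product of the primes dividing $D$.

\begin{mainthm}\label{thm3}
Let $m\geq 2$, and suppose that
\begin{equation}\label{main}
x^m+D=\pm y^n, \qquad x,n\geq 1,\quad y\geq 2,\quad D\neq 0,\quad \gcd(x,y)=1.
\end{equation}
Put $B=\max\{y,|D|^{1/n}\}$.
\begin{enumerate}
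\item[(i)] If $D=D_0q_1^{\alpha_1}\cdots q_t^{\alpha_t}$ with integers $D_0$, $t\geq 0$, $q_i\geq 2$ and $\alpha_i\geq 1$, then
\[ n\leq\Psi(B)^c\,\log(3|D_0|)\prod_{i=1}^t(2t\log q_i). \]
\item[(ii)] For every $\epsilon>0$ we have $n\ll_{m,\epsilon}(B\Rad(D))^\epsilon$, with an effective implied constant.
\end{enumerate}
\end{mainthm}

\begin{maincor}\label{cor4}
Every solution of (\ref{main}) satisfies $n\leq\Psi(y)^c\log 3|D|$.
\end{maincor}

In particular, the coprime solutions of a generalized Ramanujan--Nagell equation can be listed, by trying each $n$, in time subexponential in the number of digits of $y$ and polynomial in the number of digits of $D$.

Far stronger bounds would follow from the $abc$ conjecture. We use neither this conjecture nor the effective forms of it that have been claimed by means of inter-universal Teichm\"uller theory \cite{IUT}. Zhang has recently proposed a proof of a subexponential $abc$ inequality; see Pasten's account in \cite{Pa2}. Such an inequality gives no bound when applied to (\ref{main}), because the radical that occurs in it includes that of $x$.

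Our method descends from Bombieri's equivariant Thue--Siegel principle \cite{Bo,BoCo}, in which the box principle supplies a first good approximation. The use of semistable filtrations in Diophantine approximation is due to Faltings and W\"ustholz \cite{FW}, our bundle is a parabolic bundle in the sense of Mehta and Seshadri \cite{MS}, and interpolation determinants are due to Laurent (see for example \cite{La}). The point we add is the following. Lattices in $\Q(y^{1/m})$ have large covolume because of the primes dividing $y$, and this is the usual source of the class number and regulator. But $y^n/x^m$ is very small at these same primes. If we give the coefficient of $y^{j/m}$ a weight proportional to $j$, then the gain at these primes cancels the covolume exactly. A single additive relation between short vectors of many such lattices then yields a contradiction.

The paper is arranged as follows. In Section 2 we attach a family of lattices to a solution of (\ref{main}) and find the additive relation. In Section 3 we use this relation to define a vector bundle, prove that it is semistable, and deduce an interpolation property. In Section 4 we apply the product formula to the resulting determinant. The theorems are proved in Section 5.

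\section{A Family of Lattices}

Fix a solution of (\ref{main}), and write $\varepsilon y^n$ for its right-hand side. The integers $x$, $y$ and $D$ are pairwise coprime. Let $s$ be an integer with $1\leq s\leq n$ and $s\equiv n\pmod m$, to be chosen in Section 5, and put
\[ k=n/s,\qquad Y=\varepsilon y^s,\qquad \xi=y^{(n-s)/m}/x. \]
Let $\Omega$ be the group of $m$-th roots of unity, choose $\rho\in\CC$ with $\rho^m=Y$, and let $K=\Q(\rho,\Omega)$. Set
\[ z=\xi\rho,\qquad \sigma=\min\{1,|z|\}^{1/k},\qquad u=\log(|\rho|/\sigma). \]
Then $z^m=\varepsilon y^n/x^m$, so $|z|\neq 1$.

For a place $v$ of $K$, we let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\Q$. Sums over places are always weighted by $[K_v:\Q_v]/[K:\Q]$. At an infinite place, $|z|_v=|z|$. At a finite place, $|z|_v<1$ if and only if $v\mid y$, and then $|z|_v=|\rho|_v^k$. Hence
\begin{equation}\label{height}
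\sum_{|z|_v\geq 1}\log|z|_v=-\sum_{|z|_v<1}\log|z|_v=\frac1m\log\max\{x^m,y^n\}=ku.
\end{equation}

Let $\mathcal A=\Q[\theta]/(\theta^m-Y)$, which need not be a field. For $\gamma\in\mathcal A\otimes\R$ we write $\gamma=\sum_{j=0}^{m-1}[\gamma]_j\theta^j$, and we measure volumes in the coordinates $[\gamma]_j$. We can evaluate $\gamma$ at each root $\zeta\rho$, and
\begin{equation}\label{Fourier}
[\gamma]_j\,\rho^j=\frac1m\sum_{\zeta\in\Omega}\zeta^{-j}\gamma(\zeta\rho).
\end{equation}

We will twist by fractional powers of the function
\[ \phi(Z)=\frac{(1-Z)^m}{1-Z^m}, \qquad\text{which satisfies}\quad \prod_{\zeta\in\Omega}\phi(\zeta Z)=1. \]
For $w\in\Q$, let $\phi(Z)^w\in\Q[[Z]]$ be the branch with constant term $1$. Define $\Phi_w\in\mathcal A\otimes\R$ by
\[ \Phi_w(\zeta\rho)=\begin{cases}\phi(\zeta z)^w&\text{if }|z|<1,\\ |\phi(\zeta z)|^w&\text{if }|z|>1.\end{cases} \]
This is legitimate, since complex conjugate roots receive complex conjugate values. The product of the $m$ values is $1$, so multiplication by $\Phi_w$ preserves volumes.

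For a positive integer $d$ coprime to $xy$, let
\[ \Lambda(d)=d\,\Z[\theta]+d^{1-m}\psi\,\Z,\qquad\text{where}\quad \psi=x^{m-1}\sum_{j=0}^{m-1}(\xi\theta)^j\in\Z[\theta]. \]
Since $[\psi]_0=x^{m-1}$ is coprime to $d$, the element $d^{1-m}\psi$ has order $d^m$ modulo $d\,\Z[\theta]$. So $\Lambda(d)$ has covolume $1$. The coordinates of its elements have denominators coprime to $y$, and may be reduced modulo $Y$.

\begin{lemma}\label{finite}
Let $0<w<1/m$, $\gamma\in\Lambda(d)$ and $\zeta\in\Omega$. If $v$ lies above the prime $p$, then
\[ |\phi(\zeta z)|_v^w\,|\gamma(\zeta\rho)|_v\leq p^{\,m|\ord_p(d)-w\ord_p(D)|}. \]
\end{lemma}

\begin{proof}
The algebraic integer $\eta=x(1-\zeta z)$ satisfies $\eta\,\psi(\zeta\rho)=-D$ and $\phi(\zeta z)=-\eta^m/D$. In particular $|D|_v\leq|\eta|_v\leq 1$. For $\gamma\in d\,\Z[\theta]$, the left-hand side is at most $|d|_v/|D|_v^w$. For $\gamma=d^{1-m}\psi$ it equals
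\[ |d|_v^{1-m}\,|D|_v^{1-w}\,|\eta|_v^{mw-1}\leq\big(|D|_v^w/|d|_v\big)^{m-1}. \]
The lemma follows from the ultrametric inequality.
\end{proof}

Let $N$ be a positive integer. By a \emph{system of denominator $N$} we mean a finite set $W\subset\frac1N\Z\cap(0,\frac1{2m})$, together with a positive integer $d_w$ coprime to $xy$ for each $w\in W$. Its \emph{defect} is
\[ \delta=\sum_p\delta_p\log p,\qquad\text{where}\quad \delta_p=\max_{w\in W}|\ord_p(d_w)-w\ord_p(D)|. \]
Until the end of Section 4 we fix such a system and a positive integer $E$, and we assume that
\begin{equation}\label{hyp}
\#W\geq 4E\exp(mu/E)\qquad\text{and}\qquad k\geq 8m^2EN.
\end{equation}

\begin{lemma}\label{box}
Let $H=\exp((m-1)u/2)$. There are distinct $w_1,\dots,w_e\in W$, with $1\leq e\leq 2E$, and non-zero $\gamma_i\in\Lambda(d_{w_i})$, such that $|[\Phi_{w_i}\gamma_i]_j|\leq H\exp(-ju)$ for all $i$ and $j$, and
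\[ \sum_{i=1}^e[\gamma_i]_0\equiv 0\pmod Y,\qquad \Big|\sum_{i=1}^e[\Phi_{w_i}\gamma_i]_0\Big|\leq H\sigma^m. \]
\end{lemma}

\begin{proof}
For $w\in W$, the inequalities $|[\Phi_w\gamma]_j|\leq H\exp(-ju)$, for $0\leq j<m$, define a parallelepiped of volume $2^m$. By Minkowski's theorem it contains a non-zero $\gamma_w\in\Lambda(d_w)$.

Cover $[-EH,EH]$ by at most $3E\sigma^{-m}$ intervals of length $H\sigma^m$. To each $E$-element subset $W'$ of $W$, assign the class of $\sum_{w\in W'}[\gamma_w]_0$ modulo $Y$, and an interval containing $\sum_{w\in W'}[\Phi_w\gamma_w]_0$. There are at most $3E|Y|\sigma^{-m}=3E\exp(mu)$ possible outcomes. The number of subsets is at least $(\#W/E)^E\geq 4^E\exp(mu)$, so two different subsets have the same outcome. Take the $w_i$ to be the elements of their symmetric difference, and put $\gamma_i=\pm\gamma_{w_i}$ according to which subset contains $w_i$.
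\end{proof}

We fix $w_1,\dots,w_e$ as in Lemma \ref{box}, and write
\[ r=me,\qquad \mu=\frac{m-1}2+\frac1e. \]
By (\ref{hyp}) we have
\begin{equation}\label{klarge}
k\geq 4rmN.
\end{equation}
Let $\Lambda$ be the lattice of all $\gamma=(\gamma_1,\dots,\gamma_e)\in\bigoplus_i\Lambda(d_{w_i})$ with $\sum_i[\gamma_i]_0\equiv 0\pmod Y$. Let $\|\gamma\|$ be the largest of the $r$ numbers
\[ \sigma^{-m}\Big|\sum_{i=1}^e[\Phi_{w_i}\gamma_i]_0\Big| \qquad\text{and}\qquad \exp(ju)\,\big|[\Phi_{w_i}\gamma_i]_j\big|\quad\text{for }(i,j)\neq(1,0). \]
The lattice $\Lambda$ has covolume at most $|Y|$, and the unit ball of this norm has volume $2^r\sigma^m\exp(-r(m-1)u/2)$. Let $\lambda_1\leq\dots\leq\lambda_r$ be the successive minima, attained at linearly independent vectors $\gamma^{(1)},\dots,\gamma^{(r)}\in\Lambda$. Minkowski's second theorem and Lemma \ref{box} give
\begin{equation}\label{minima}
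\sum_{h=1}^r\log\lambda_h\leq r\mu u\qquad\text{and}\qquad \log\lambda_1\leq\mu u-\frac ue.
\end{equation}

We now express the properties of $\Lambda$ one place at a time. Let $a=(i,\zeta)$ run over the $r$ pairs with $1\leq i\leq e$ and $\zeta\in\Omega$. For $\gamma\in\Lambda$ write $\gamma_a=\gamma_i(\zeta\rho)\in K$, and put
\begin{equation}\label{fa}
f_a(Z)=\phi(\zeta Z)^{w_i}=\prod_{\omega\in\Omega}(1-\omega Z)^{\chi_{a,\omega}},\qquad \chi_{a,\omega}=\begin{cases}(m-1)w_i&\text{if }\omega=\zeta,\\-w_i&\text{if }\omega\neq\zeta.\end{cases}
\end{equation}
We will use the elementary fact that
\begin{equation}\label{binom}
N^{2l}\binom{\tau}{l}\in\Z\qquad\text{for }\tau\in\tfrac1N\Z\text{ and }l\geq 0.
\end{equation}
Indeed, $\tau\in\Z_p$ when $p\nmid N$, and $\ord_p(l!)\leq l$ when $p\mid N$.

In $r$ variables $U_a$, define the linear forms
\[ \ell_{i,j}=\frac1m\sum_{\zeta\in\Omega}\zeta^{-j}U_{i,\zeta}\quad(0\leq j<m),\qquad \ell_*=\sum_{i=1}^e\ell_{i,0}. \]
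The form $\ell_*$ and the forms $\ell_{i,j}$ with $(i,j)\neq(1,0)$ make up a basis, which we list as $\ell_1,\dots,\ell_r$. We give its members the \emph{weights}
\[ \wt(\ell_{i,j})=j,\qquad\wt(\ell_*)=m. \]
The sum of the weights is $r\mu$. Since $U_{i,\zeta}=\sum_j\zeta^j\ell_{i,j}$ and $\ell_{1,0}=\ell_*-\sum_{i>1}\ell_{i,0}$, we see that
\begin{equation}\label{coeffs}
\text{each coordinate of $U_a$ in the basis $\ell_1,\dots,\ell_r$ is $0$ or a root of unity.}
\end{equation}

\begin{lemma}\label{local}
Let $\gamma\in\Lambda$, and let $v$ be a place of $K$.
\begin{enumerate}
\item Suppose that $|z|_v\geq 1$. For $a=(i,\zeta)$, the number $|\phi(\zeta z)|_v^{w_i}|\gamma_a|_v$ is at most $r\|\gamma\|$ if $v$ is infinite, and at most $p^{m\delta_p}$ if $v\mid p$.
\item Suppose that $|z|_v<1$. Then the series $f_a(z)$ converge in $K_v$, and the point $U$ with coordinates $U_a=f_a(z)\gamma_a$ satisfies, for $1\leq h\leq r$,
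\[ |\ell_h(U)|_v\leq\begin{cases}\|\gamma\|\cdot|z|_v^{\wt(\ell_h)/k}&\text{if $v$ is infinite},\\ |z|_v^{\wt(\ell_h)/k}&\text{if $v$ is finite}.\end{cases} \]
If $v$ is finite, we also have $|z/N^2|_v<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be infinite, and embed $K$ in $\CC$ by means of $v$. Put $U_{i,\zeta}=(\Phi_{w_i}\gamma_i)(\zeta\rho)$. By (\ref{Fourier}) and the definition of the norm, $|\ell_h(U)|\leq\|\gamma\|\sigma^{\wt(\ell_h)}$. If $|z|<1$, this is (2). If $|z|>1$, it gives $|U_a|\leq r\|\gamma\|$ by (\ref{coeffs}), which is (1).

Let $v\mid p$. Then (1) follows from Lemma \ref{finite}. In (2) we have $p\mid y$, so $|\rho|_v\leq p^{-1/m}$. By (\ref{klarge}),
\[ (k-m)/m\geq 4rN-1\geq m+2N\geq\ord_p(mN^2), \]
and so $|z/N^2|_v\leq|m\rho^m|_v<1$. By (\ref{binom}), the series $f_a(z)$ converges and $|f_a(z)-1|_v\leq|m\rho^m|_v$. The numbers $[\gamma_i]_j$ and $\gamma_a$ are integral at $v$. Using (\ref{Fourier}), we obtain the $v$-adic congruences
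\[ \ell_{i,j}(U)\equiv[\gamma_i]_j\,\rho^j,\qquad \ell_*(U)\equiv\sum_i[\gamma_i]_0\equiv 0\pmod{\rho^m}. \]
As $|\rho|_v=|z|_v^{1/k}$, this proves (2).
\end{proof}

\section{Constructing a Semistable Bundle}

In this section we work over $\CC$. The \emph{slope} of a vector bundle on a smooth projective curve of genus $g$ is its degree divided by its rank. The bundle is \emph{semistable} if no non-zero subbundle has larger slope. We need three standard facts.
\begin{enumerate}
\item[(S1)] Among the non-zero subbundles of largest slope, there is a unique one of largest rank \cite[Section 1.3]{HL}.
\item[(S2)] The $A$-th symmetric power of a semistable bundle is semistable, and has $A$ times its slope. This holds because it is a direct summand of the $A$-th tensor power, which is semistable by \cite[Theorem 3.1.4]{HL}.
\item[(S3)] A semistable bundle of slope greater than $2g-2$ has $H^1=0$, by Serre duality.
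\end{enumerate}

Let $V$ be the $\CC(Z)$-vector space with basis the $r$ variables $X_a$. For $P\in\PP^1(\CC)$, put $\ord_P(f_a)=\chi_{a,\omega}$ if $P=\omega^{-1}\in\Omega$, and $\ord_P(f_a)=0$ if $P\notin\Omega$. Note that $\sum_P\ord_P(f_a)=0$. For $P\neq 0$ define
\[ \nu_P\Big(\sum_a g_aX_a\Big)=\min_a\big(\ord_P(g_a)-\ord_P(f_a)\big). \]
At $P=0$ we set $U_a=f_a(Z)X_a$. The forms $\ell_h$ then become a basis of $V\otimes\CC((Z))$, related to the basis $X_a$ by a matrix in $\mathrm{GL}_r(\CC[[Z]])$. Define
\[ \nu_0\Big(\sum_h g_h\ell_h\Big)=\min_h\Big(\ord_0(g_h)+\frac{\wt(\ell_h)}k\Big). \]
We extend each $\nu_P$ to exterior and symmetric powers of $V$ by the same formulae, using products of the basis vectors and adding the shifts attached to the factors.

Let $M=Nn$, which is a common denominator for all these shifts. Let $\pi:C\to\PP^1$ be the cyclic cover of degree $M$ obtained by adjoining an $M$-th root of $Z(1-Z^m)$. It is totally ramified above $0$ and $\Omega$, and unramified above all other finite points. By the Riemann--Hurwitz formula, its genus satisfies
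\begin{equation}\label{genus}
2g-2<mM.
\end{equation}
Each point of $C$ above $P$ determines an extension of $\ord_P$ to $\CC(C)$, and hence of $\nu_P$ to $V\otimes\CC(C)$. Let $\mathcal V$ be the vector bundle on $C$ whose local sections are the vectors at which these extensions are non-negative. The Galois group of $\pi$ acts on $\mathcal V$. Every shift lies in the value group of the extended $\ord_P$, so the exterior and symmetric powers of $\mathcal V$ are also described by the conditions $\nu_P\geq 0$. In particular, if $V'$ is a subspace of $V$ and $\Pi$ is the exterior product of a basis of $V'$, then the corresponding subbundle $\mathcal V'$ has
\begin{equation}\label{degree}
\deg\mathcal V'=M\sum_{P\in\PP^1}\nu_P(\Pi).
\end{equation}
Taking $V'=V$ shows that $\mathcal V$ has slope $M\mu/k$.

\begin{proposition}\label{semistable}
The bundle $\mathcal V$ is semistable.
\end{proposition}

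\begin{proof}
The subbundle in (S1) is Galois invariant, and so comes from a subspace of $V$. It is therefore enough to show that $\sum_P\nu_P(\Pi)\leq\mu\dim V'/k$ for every non-zero subspace $V'$ of $V$. Write $\Pi=\sum_\Sigma g_\Sigma X_\Sigma$, where $\Sigma$ runs over the sets of $\dim V'$ indices and $X_\Sigma=\bigwedge_{a\in\Sigma}X_a$.

Suppose first that $V'$ is not spanned by a subset of the $X_a$. From a basis in reduced echelon form, we see that there are sets $\Sigma$ and $\Sigma'$ with $g_\Sigma g_{\Sigma'}\neq 0$, where $\Sigma'$ is obtained from $\Sigma$ by replacing one index $a$ by another index $a'$. The divisor
\[ \mathcal D_\Sigma=\sum_P\Big(\ord_P(g_\Sigma)-\sum_{a''\in\Sigma}\ord_P(f_{a''})\Big)P \]
has degree $0$ and coefficients in $\frac1N\Z$, and so does $\mathcal D_{\Sigma'}$. By (\ref{fa}), the vectors $(\chi_{a,\omega})_\omega$ and $(\chi_{a',\omega})_\omega$ are different and have entries in $(-\frac12,\frac12)$. They are therefore incongruent modulo $\Z^m$, and so $\mathcal D_\Sigma\neq\mathcal D_{\Sigma'}$. It follows that the pointwise minimum of these two divisors has degree at most $-1/N$. For $P\neq0$, the number $\nu_P(\Pi)$ is at most the coefficient of $P$ in this minimum. For $P=0$ it exceeds that coefficient by at most $rm/k$. By (\ref{klarge}),
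\[ \sum_P\nu_P(\Pi)\leq-\frac1N+\frac{rm}k<0. \]

Suppose now that $\Pi=X_\Sigma$. The points $P\neq 0$ contribute $0$ in total. Let $V_\Sigma$ be the $\CC$-span of the $U_a$ with $a\in\Sigma$. For $1\leq l\leq m$, let $\mathcal F^l$ be the $\CC$-span of the $\ell_h$ of weight at least $l$. Choosing a basis of $V_\Sigma$ adapted to this filtration, we find that
\[ k\,\nu_0(\Pi)=\sum_{l=1}^m\dim(V_\Sigma\cap\mathcal F^l). \]
A vector $\sum_a\beta_aU_a$ equals $\sum_{i,j}b_{i,j}\ell_{i,j}$, where $b_{i,j}=\sum_\zeta\beta_{i,\zeta}\zeta^j$. It lies in $\mathcal F^l$ if and only if
\[ b_{1,0}=\dots=b_{e,0}\qquad\text{and}\qquad b_{i,j}=0\quad\text{for all $i$ and }1\leq j<l. \]
Let $m_i$ be the number of $\zeta$ with $(i,\zeta)\in\Sigma$. By Vandermonde's determinant, the kernel of the functional $b_{1,0}$ on $V_\Sigma\cap\mathcal F^l$ has dimension $\sum_i\max\{m_i-l,0\}$. If $m_i<l$ for some $i$, then the equations $b_{i,1}=\dots=b_{i,l-1}=0$ force $\beta_{i,\zeta}=0$ for all $\zeta$, and so this functional is zero. Summing over $l$ gives
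\[ k\,\nu_0(\Pi)\leq\sum_{i=1}^e\frac{m_i(m_i-1)}2+\min_i m_i\leq\Big(\frac{m-1}2+\frac1e\Big)\sum_{i=1}^em_i=\mu\dim V', \]
as required.
\end{proof}

Let $A$, $L$ and $b$ be positive integers with
\begin{equation}\label{ALb}
L\geq Am/k\qquad\text{and}\qquad b\geq L-A\mu/k+m+1.
\end{equation}
Let $\mathcal P$ be the $\CC$-vector space of all $F(Z;X)\in\Sym^AV$ whose coefficients are regular at $0$, and which satisfy $\nu_\infty(F)\geq-b$ and $\nu_P(F)\geq 0$ for $P\neq 0,\infty$. For a multi-index $I=(I_a)$ with $|I|=A$, put
\[ \chi_{I,\omega}=\sum_aI_a\chi_{a,\omega},\qquad\tau_{I,\omega}=\lceil\chi_{I,\omega}\rceil-\chi_{I,\omega}\in\tfrac1N\Z\cap[0,1). \]
Since $\sum_\omega\chi_{I,\omega}=0$, a basis of $\mathcal P$ is given by the elements
\begin{equation}\label{basis}
Z^j\prod_{\omega\in\Omega}(1-\omega Z)^{\lceil\chi_{I,\omega}\rceil}\,X^I=Z^j\prod_{\omega\in\Omega}(1-\omega Z)^{\tau_{I,\omega}}\,U^I,\qquad 0\leq j\leq b-\sum_\omega\tau_{I,\omega}.
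\end{equation}
Each $F\in\mathcal P$ has an expansion
\begin{equation}\label{expansion}
F=\sum_{l\geq 0}\ \sum_{|J|=A}\Gamma_{l,J}(F)\,Z^l\ell^J,\qquad\text{where}\quad\ell^J=\ell_1^{J_1}\cdots\ell_r^{J_r}.
\end{equation}
Write $\wt(J)=\sum_hJ_h\wt(\ell_h)$. We call the functional $\Gamma_{l,J}$ \emph{low} if $l+\wt(J)/k<L$, and we let $\mathcal P_0$ be the common kernel of the low functionals.

\begin{proposition}\label{onto}
The map $F\mapsto F(z;X)$ sends $\mathcal P_0$ onto the space of complex forms of degree $A$ in the $X_a$.
\end{proposition}

\begin{proof}
Let $\mathcal W=\Sym^A\mathcal V\otimes\pi^*\mathcal O(b[\infty]-L[0])$. The Galois invariant global sections of $\mathcal W$ are the $F\in\Sym^AV$ with $\nu_0(F)\geq L$, $\nu_\infty(F)\geq-b$ and $\nu_P(F)\geq 0$ elsewhere. Since $L\geq Am/k$, such an $F$ is regular at $0$. So these sections form exactly the space $\mathcal P_0$.

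By Proposition \ref{semistable} and (S2), the bundle $\mathcal W(-\pi^*[z])$ is semistable of slope $M(A\mu/k+b-L-1)\geq mM$. Its $H^1$ vanishes, by (\ref{genus}) and (S3). The values of a global section of $\mathcal W$ at the $M$ points above $z$ can therefore be prescribed at will. As $z\notin\{0,\infty\}\cup\Omega$, the fibre of $\mathcal W$ at each of these points is the space of forms of degree $A$. We prescribe the same form at all of them, and average the resulting section over the Galois group.
\end{proof}

\section{An Interpolation Determinant}

We now play Proposition \ref{onto} against the short vector in (\ref{minima}).

\begin{proposition}\label{key}
Suppose that a system of denominator $N$ and defect $\delta$, and a positive integer $E$, satisfy (\ref{hyp}). Then
\[ u\leq c_0E^2\big(E^2\log 2E+\delta\big). \]
\end{proposition}

\begin{proof}
We take
\[ A_1=\lceil 4(m+2)ek\rceil,\quad A=rA_1,\quad L=\lceil Am/k\rceil,\quad b=\lceil L-A\mu/k\rceil+m+1. \]
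These satisfy (\ref{ALb}). Using (\ref{klarge}), we also have
\begin{equation}\label{params}
L\leq(4m+10)r^2,\qquad LN\leq A,\qquad (b-L)k\leq-A\mu+\frac{A_1}{4e}.
\end{equation}

Let $S_1,\dots,S_r$ be new variables. For $|J|=A$, let $\Theta_J(F)$ be the coefficient of $S^J$ in $F(z;X)$ after the substitution $X_a=\sum_h\gamma_a^{(h)}S_h$. This substitution is invertible, because $\gamma^{(1)},\dots,\gamma^{(r)}$ is a basis of $\mathcal A^e$. By Proposition \ref{onto}, the $\Theta_J$ are linearly independent on $\mathcal P_0$.

Let $\mathcal J$ be the set of $J$ with $|J|=A$ and $J_1\geq A_1$, and let $R_1=\#\mathcal J$. Then
\begin{equation}\label{third}
R_1\Big/\binom{A+r-1}{r-1}=\prod_{h=1}^{r-1}\frac{A-A_1+h}{A+h}\geq\Big(1-\frac1r\Big)^{r-1}>\frac13.
\end{equation}
The set $\mathcal J$ is the translate by $(A_1,0,\dots,0)$ of the set of all multi-indices of size $A-A_1$. Writing $\lambda^J=\prod_h\lambda_h^{J_h}$, we deduce from (\ref{minima}) that
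\begin{equation}\label{average}
\frac1{R_1}\sum_{J\in\mathcal J}\log\lambda^J=A_1\log\lambda_1+\frac{A-A_1}r\sum_{h=1}^r\log\lambda_h\leq A\mu u-\frac{A_1u}e.
\end{equation}

Choose a maximal linearly independent set of low functionals on $\mathcal P$, and adjoin the $\Theta_J$ with $J\in\mathcal J$. The resulting $R$ functionals are linearly independent, and by (\ref{third}),
\begin{equation}\label{size}
R\leq(L+1)\binom{A+r-1}{r-1}\leq\min\{6LR_1,\ (L+1)r^A\}.
\end{equation}
Evaluating them at $R$ suitable elements of the basis (\ref{basis}) gives a square matrix with determinant $\Delta\in K^*$. We index its rows by the functionals, and estimate $\Delta$ at every place $v$ of $K$.

Let $F$ be one of the elements (\ref{basis}). For $0\leq\tau<1$, the absolute values of the coefficients of $(1-Z)^\tau$ add up to at most $2$. So (\ref{binom}) and (\ref{coeffs}) give
\begin{equation}\label{Gamma}
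\sum_{l,J}|\Gamma_{l,J}(F)|_v\leq 2^mr^A\quad(v\text{ infinite}),\qquad|\Gamma_{l,J}(F)|_v\leq|N|_v^{-2l}\quad(v\text{ finite}).
\end{equation}
This bounds the entries in the low rows, where $l<L$. For the rows $\Theta_J$ there are two cases.

Suppose that $|z|_v\geq 1$. We have
\[ \prod_\omega|1-\omega z|_v^{\lceil\chi_{I,\omega}\rceil}=\prod_\omega|1-\omega z|_v^{\tau_{I,\omega}}\prod_{a=(i,\zeta)}|\phi(\zeta z)|_v^{w_iI_a}, \]
and $j+\sum_\omega\tau_{I,\omega}\leq b$. The coefficient of $S^J$ in a product of $A$ linear forms is a sum of at most $r^A$ terms. Hence Lemma \ref{local}(1) gives
\begin{equation}\label{far}
|\Theta_J(F)|_v\leq\begin{cases}2^mr^{2A}\lambda^J|z|_v^b&\text{if $v$ is infinite},\\ p^{mA\delta_p}|z|_v^b&\text{if }v\mid p.\end{cases}
\end{equation}

Suppose instead that $|z|_v<1$. We may then put $Z=z$ in (\ref{expansion}), and obtain in $K_v$ the identity
\begin{equation}\label{series}
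\Theta_J(F)=\sum_{l,J'}\Gamma_{l,J'}(F)\,z^l\beta_{J',J}.
\end{equation}
Here $\beta_{J',J}$ is the coefficient of $S^J$ in $\ell^{J'}$ after the substitution $U_a=f_a(z)\sum_h\gamma_a^{(h)}S_h$, and it does not depend on $F$. By Lemma \ref{local}(2), $|\beta_{J',J}|_v$ is at most $r^A\lambda^J|z|_v^{\wt(J')/k}$ if $v$ is infinite, and at most $|z|_v^{\wt(J')/k}$ if $v$ is finite. Every low functional is a $K$-linear combination of the chosen ones. So we may delete the low terms from (\ref{series}) by row operations over $K_v$, and this does not change $\Delta$. The terms that remain have $l+\wt(J')/k\geq L$. By (\ref{Gamma}), the new entries $\Theta'_J(F)$ satisfy
\begin{equation}\label{near}
|\Theta'_J(F)|_v\leq\begin{cases}2^mr^{2A}\lambda^J|z|_v^L&\text{if $v$ is infinite},\\ |N|_v^{-2L}|z|_v^L&\text{if $v$ is finite}.\end{cases}
\end{equation}
For finite $v$ we have used $|z/N^2|_v<1$ to bound the terms with $l>L$.

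We insert (\ref{Gamma}), (\ref{far}) and (\ref{near}) into the product formula for $\Delta$, with a factor $R!\leq R^R$ at the infinite places. By (\ref{height}), the result is
\begin{align*}
0\leq{}&R\big(\log R+m\log 2+2A\log r+2L\log N\big)\\
&+R_1\big((b-L)ku+mA\delta\big)+\sum_{J\in\mathcal J}\log\lambda^J.
\end{align*}
By (\ref{params}) and (\ref{size}), the first term on the right is at most $6LR_1\cdot 9A\log r$. We bound the others by (\ref{params}) and (\ref{average}). The two occurrences of $A\mu u$ cancel, and on dividing by $R_1A$ we are left with
\[ \frac{3u}{4re}\leq 54(4m+10)\,r^2\log r+m\delta. \]
Since $r=me$ and $e\leq 2E$, the proposition follows.
\end{proof}

\section{Bounding the Exponents}

We no longer assume (\ref{hyp}). Write $D=D_0q_1^{\alpha_1}\cdots q_t^{\alpha_t}$ as in Theorem \ref{thm3}. Given positive integers $Q_0,\dots,Q_t$, put
\[ \delta^*=\frac{\log|D_0|}{Q_0}+\sum_{i=1}^t\frac{\log q_i}{Q_i}. \]

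\begin{lemma}\label{system}
For every positive integer $N_0$ there is a system with $\#W=N_0$, of denominator $N\leq 4mN_0Q_0\cdots Q_t$ and defect at most $\delta^*$.
\end{lemma}

\begin{proof}
Let $Q=Q_1\cdots Q_t$ and $N=2mQ_0(N_0Q+1)$. Cut $(\R/\Z)^t$ into $Q$ boxes with sides $1/Q_1,\dots,1/Q_t$. Some box contains the point $(j\alpha_i/N)_i$ for $N_0+1$ of the integers $0\leq j\leq N_0Q$. Subtract the least of these integers from the others, and divide by $N$. This gives $N_0$ numbers $w\in\frac1N\Z$ with $0<w<1/(2mQ_0)$, for each of which there are integers $b_i\geq 0$ with $|b_i-w\alpha_i|\leq 1/Q_i$. The integer $d_w=\prod_iq_i^{b_i}$ is coprime to $xy$, and
\[ |\ord_p(d_w)-w\ord_p(D)|\leq\frac{\ord_p(D_0)}{Q_0}+\sum_{i=1}^t\frac{\ord_p(q_i)}{Q_i}. \]
The right-hand side does not depend on $w$, and so the defect is at most $\delta^*$.
\end{proof}

\begin{proposition}\label{general}
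Let $E$ be a positive integer, and let $T\geq\log 2B$ be a real number with
\begin{equation}\label{T}
T>c_0E^2\big(E^2\log 2E+\delta^*\big).
\end{equation}
Then $n\leq c_1\,TE^2\exp(2mT/E)\,Q_0\cdots Q_t$.
\end{proposition}

\begin{proof}
Let $u_1=\frac1{mn}\log\max\{x^m,y^n\}$. Since $x^m\leq 2B^n$, we have $\log 2\leq mu_1\leq T$. Let $s$ be the least positive integer with $s\equiv n\pmod m$ and $su_1\geq T$. Then $su_1\leq 2T$, and so $s<3mT$. We may therefore assume that $s\leq n$, and use this $s$ in Section 2. By (\ref{height}) we have $u=su_1$, so $T\leq u\leq 2T$.

Apply Lemma \ref{system} with $N_0=\lceil 4E\exp(2mT/E)\rceil$. The resulting system satisfies the first inequality in (\ref{hyp}). By (\ref{T}), the conclusion of Proposition \ref{key} is false. So the second inequality in (\ref{hyp}) must fail, and
\[ n=ks<8m^2EN\cdot 3mT\leq 96m^4\,TEN_0\,Q_0\cdots Q_t. \qedhere \]
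\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For (i), take $Q_0=\lceil\log 3|D_0|\rceil$ and $Q_i=\lceil t\log q_i\rceil\leq 2t\log q_i$, so that $\delta^*\leq 2$. Take
\[ T=\max\{\log 2B,c_3\},\qquad E=\big\lfloor c_2(T/\log T)^{1/4}\big\rfloor. \]
If $c_2$ is small enough, and $c_3$ is then large enough, we have $E\geq 1$ and (\ref{T}) holds. Moreover $T/E\ll_m T^{3/4}(\log T)^{1/4}\ll_m\log\Psi(B)$, so Proposition \ref{general} gives (i).

For (ii), let $q_1,\dots,q_t$ be the primes dividing $D$, so that $D_0=\pm1$. Take
\[ T=\max\{\log(2B\Rad(D)),c_4\},\quad E=\lfloor\log T\rfloor,\quad Q_0=1,\quad Q_i=\lceil 2c_0E^2\rceil. \]
Then $c_0E^2\delta^*\leq T/2$, and (\ref{T}) holds if $c_4$ is large enough. From $t!\leq\Rad(D)\leq\exp(T)$ we get $t\ll T/\log T$. Proposition \ref{general} now gives
\[ \log n\ll_m\frac{T\log\log T}{\log T}, \]
which implies (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
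Apply Theorem \ref{thm3}(i) with $t=1$ and $D_0=\pm1$, so that $B=\max\{y,q^{\alpha/n}\}$. Since $\alpha\log q\leq n\log B$ and $\log B\leq\Psi(B)$, we obtain
\begin{equation}\label{both}
n\leq\Psi(B)^{c_5}\log q\qquad\text{and}\qquad\alpha\leq\Psi(B)^{c_5+1}.
\end{equation}
Equation (\ref{FC}) and its hypotheses are symmetric in the pairs $(y,n)$ and $(q,\alpha)$. For (i) we may therefore assume that $q^\alpha\leq y^n$. Then $B=y$, and (i) follows from (\ref{both}). For (ii), we exchange the two pairs in the second inequality of (\ref{both}). This gives
\[ n\leq\Psi\big(\max\{q,y^{n/\alpha}\}\big)^{c_5+1}\leq\Psi(q^\kappa)^{c_5+1}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor2} and \ref{cor4}]
If one of the two inequalities in Corollary \ref{cor2} fails, then the corresponding part of Theorem \ref{thm1}, applied to $|x|$ and $|y|$, gives $\log n\ll(\log q)^{15/16}(\log\log q)^{1/4}$. For large $q$ this contradicts $n>q^\epsilon$. Corollary \ref{cor4} is trivial if $|D|\geq y^n$. Otherwise $B=y$, and it is the case $t=0$ of Theorem \ref{thm3}(i).
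\end{proof}

It remains to explain why $\kappa$ appears in Theorem \ref{thm1}(ii). The cancellation of the terms $A\mu u$ in Section 4 requires the lattice to satisfy the conditions of Lemma \ref{local}(2), with one and the same $k$, at every place where $z$ is small. To bound $n$ in terms of $q$ we let $q^\alpha$ play the role of $y^n$, so that $z^m=\pm q^\alpha/x^m$ and $k\leq\alpha$. If $q^\alpha$ is a very small power of $x$, then nearly all of the height of $z$ comes from the infinite places, and $u$ is much larger than $\log q$. Lemma \ref{box} then needs a correspondingly larger set $W$. In this range, which contains the large solutions of $x^2\pm q=y^n$, we do not know how to remove the class number and regulator from the bound for $n$.

\begin{thebibliography}{99}

\bibitem{BaBe} M. Bauer and M. A. Bennett, \emph{Applications of the hypergeometric method to the generalized Ramanujan--Nagell equation}, Ramanujan J. \textbf{6} (2002), 209--270.

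\bibitem{BeBu} M. A. Bennett and Y. Bugeaud, \emph{Effective results for restricted rational approximation to quadratic irrationals}, Acta Arith. \textbf{155} (2012), 259--269.

\bibitem{BMS} M. A. Bennett, P. Michaud-Jacobs and S. Siksek, \emph{$\Q$-curves and the Lebesgue--Nagell equation}, J. Th\'eor. Nombres Bordeaux \textbf{35} (2023), 495--510.

\bibitem{BeSi} M. A. Bennett and S. Siksek, \emph{Differences between perfect powers: prime power gaps}, Algebra Number Theory \textbf{17} (2023), 1789--1846.

\bibitem{Beu} F. Beukers, \emph{On the generalized Ramanujan--Nagell equation I}, Acta Arith. \textbf{38} (1981), 389--410.

\bibitem{Bo} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbb G_m$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{20} (1993), 61--89.

\bibitem{BoCo} E. Bombieri and P. B. Cohen, \emph{Effective Diophantine approximation on $\mathbb G_m$, II}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{24} (1997), 205--225.

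\bibitem{Bu} Y. Bugeaud, \emph{On the Diophantine equation $x^2-p^m=\pm y^n$}, Acta Arith. \textbf{80} (1997), 213--223.

\bibitem{Bu26} Y. Bugeaud, \emph{On the difference between perfect powers and integral $S$-units}, arXiv:2604.27490.

\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{vKM} R. von K\"anel and B. Matschke, \emph{Solving $S$-unit, Mordell, Thue, Thue--Mahler and generalized Ramanujan--Nagell equations via Shimura--Taniyama conjecture}, arXiv:1605.06079.

\bibitem{La} M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. \textbf{66} (1994), 181--199.

\bibitem{Lom} D. Lombardo, \emph{Interpolation determinants and the Lebesgue--Nagell equation $a^2-D=b^p$}, arXiv:2609.23899.

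\bibitem{MS} V. B. Mehta and C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. \textbf{248} (1980), 205--239.

\bibitem{IUT} S. Mochizuki, I. Fesenko, Y. Hoshi, A. Minamide and W. Porowski, \emph{Explicit estimates in inter-universal Teichm\"uller theory}, Kodai Math. J. \textbf{45} (2022), 175--236.

\bibitem{MuPa} M. R. Murty and H. Pasten, \emph{Modular forms and effective Diophantine approximation}, J. Number Theory \textbf{133} (2013), 3739--3754.

\bibitem{Pa1} H. Pasten, \emph{Power-saving bounds for Thue--Mahler and Mordell equations}, arXiv:2608.23559.

\bibitem{Pa2} H. Pasten, \emph{A bound related to the $abc$ conjecture}, arXiv:2612.02284.

\bibitem{Sch} A. Schinzel, \emph{On two theorems of Gelfond and some of their applications}, Acta Arith. \textbf{13} (1967), 177--236.

\end{thebibliography}

\end{document}
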